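\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}\newcommand{\CK}{\mathcal K}\newcommand{\CM}{\mathcal M}
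\newcommand{\CN}{\mathcal N}\newcommand{\CQ}{\mathcal Q}\newcommand{\CW}{\mathcal W}
\newcommand{\GA}{\mathfrak A}
\renewcommand{\phi}{\varphi}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bigfree}{\mathop{\text{\Large$\ast$}}}

\begin{document}

\title{Continuous Free Products, L\'evy Bases\\ and Black Noise in Free Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A free factorization attaches a von Neumann algebra to each set in a ring of
sets, in such a way that disjoint unions become free products. Free L\'evy bases
generate such systems, and this paper proves a converse: over a $\delta$-ring,
every free factorization is the free product of fixed atoms, a free Gaussian
part and a free Poisson part, with uniquely determined data. No continuity,
separability or traciality is assumed, and in this generality the analogous
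statement for classical independence is false. It follows that the free group
factor is the only solid separable II$_1$ factor which is an atomless free
product over a $\sigma$-algebra. Finally a Euclidean invariant free black noise
is constructed in every dimension, so that the converse fails over rings of
regular domains.
\end{abstract}

\section{Introduction}

In \cite{Fe71} J.~Feldman proposed to describe a noise by the $\sigma$-fields it
generates, rather than by a particular family of random variables. One attaches
a $\sigma$-field to each set in some index family, and requires that disjoint
sets carry independent $\sigma$-fields which together generate that of their
union. Kingman's completely random measures \cite{Ki67} and the L\'evy bases of
Rajput and Rosi\'nski \cite{RR} produce such \emph{factorizations}. Feldman asked
whether there are any others, provided that the factorization is complete, i.e.\
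closed under arbitrary infima and suprema. Four decades later B.~Tsirelson
\cite{Ts14} proved that there are not. Completeness is essential, since Tsirelson
and Vershik \cite{TV98} had found a factorization over the intervals of the line
which contains no non-constant additive process at all. Such an object is called
a \emph{black noise}. A related theory for type I factors goes back to Araki and
Woods \cite{AW66}.

In free probability the theory has been developed starting from the random
variables. Glockner, Sch\"urmann and Speicher \cite{GSS} realized free L\'evy
processes with moments on the full Fock space, and Barndorff-Nielsen and
Thorbj{\o}rnsen \cite{BNT05} obtained a free L\'evy-It\^o decomposition. Collet,
Leisen and Thorbj{\o}rnsen \cite{CLT} introduced free completely random measures
and free L\'evy bases on $\delta$-rings. They proved a Kingman decomposition
under moment conditions, and a L\'evy-It\^o decomposition in distribution. Yang
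\cite{Ya25} constructed free Poisson algebras over arbitrary weights and
identified the von Neumann algebras generated by free L\'evy processes. In all
these works an additive family of operators is part of the input. This leaves
Feldman's question, which decides how much of free independence the theory of
L\'evy bases accounts for. Suppose that we are only given von Neumann algebras
$\CM_E$, indexed by the sets of a ring $\CE$, such that
\begin{itemize}
\item $\CM_E$ and $\CM_F$ are freely independent whenever $E\cap F=\emptyset$;
\item in that case $\CM_E$ and $\CM_F$ generate $\CM_{E\cup F}$.
\end{itemize}
Must these algebras be generated by additive families?

We prove that the answer is yes over every $\delta$-ring, and we classify the
systems that occur. They are exactly those of the form
\begin{equation}\label{eq:intro}
\CM_E=\Big(\bigfree_{\omega\ni E}\CM_\omega\Big)*\Gamma(q(E)K)*\Gamma(z(E)\CN,\psi).
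\end{equation}
The first factor consists of fixed atoms. The second is a free Araki-Woods
algebra, and the third is the free Poisson algebra of a von Neumann algebra $\CN$
with a weight $\psi$. Thus $(\CN,\psi)$ takes the place of the L\'evy measure.
All the data are uniquely determined, and the underlying state need not be a
trace.

The theorem is stronger than its classical model in one important respect:
nothing is assumed about the behaviour of $\CM_E$ under limits of sets. For
classical independence this would be false (Remark~\ref{rem:tensor}). The reason
for the difference is that a word in a free product alternates only finitely
often between $\CM_E$ and the algebra of the complement of $E$. We show that a
vector which is not generated by additive elements would alternate infinitely
often for one suitably chosen set $E$.

The classification yields a characterization of free group factors which does not
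mention generators. A separable II$_1$ factor is a free group factor if and only
if it is solid and admits an atomless free factorization over a $\sigma$-algebra.
By the recent isomorphism theorem \cite{OA26} there is therefore exactly one such
factor. In the opposite direction we show that the answer to Feldman's question
is no for rings of regular domains. In every dimension $d$ the algebra of free
white noise over $\R^d$ carries a second Euclidean invariant factorization, which
is black. To our knowledge this is the first free black noise.

Several ideas are taken from earlier work. The random words in
Section~\ref{sec:length} are an ordered version of Tsirelson's spectral sets, and
the use of sparse random sets comes from \cite{Ts14}. The boundedness of the
projection onto words of length one is due to Voiculescu \cite{Vo98} and to
Ricard and Xu \cite{RX}. The product of additive elements in Section~\ref{sec:LI}
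is a free covariation in the sense of Anshelevich \cite{An00}, and the reading of
the L\'evy-It\^o decomposition as the splitting of a degenerate Hilbert algebra
is Yang's \cite{Ya25}. That a black noise can be produced by non-linear
operations on a rapidly decreasing sequence of scales is the idea of \cite{TV98}.

Section~\ref{sec:prelim} collects the background material. In
Section~\ref{sec:FF} we define free factorizations and state the main results.
Section~\ref{sec:length} shows that over a $\delta$-ring the additive elements
generate, and Section~\ref{sec:LI} derives the decomposition \eqref{eq:intro}.
Free group factors are treated in Section~\ref{sec:FGF}. The construction of the
black noise is independent of Sections~\ref{sec:LI} and~\ref{sec:FGF}, and it is
postponed to Section~\ref{sec:black}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rings of sets and ultrafilters}

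A $\delta$-ring is a ring of subsets of a set $X$ which is closed under countable
intersections. Its members contained in a fixed member $E$ form a
$\sigma$-algebra on $E$.

Let $\CE$ be an algebra of subsets of $X$. A \emph{partition} will always be a
finite partition $\pi$ of $X$ into sets from $\CE$, called cells. Empty cells are
discarded. The partitions are directed by refinement, and $\lim_\pi$ refers to
this order. The ultrafilters $\omega$ of $\CE$ form a compact space, the Stone
space, whose clopen sets are identified with the members of $\CE$. By
compactness, an increasing function $f\colon\CE\to[0,\infty)$ satisfies
\begin{equation}\label{eq:compact}
\inf_{E\in\omega}f(E)=0\ \text{ for all }\omega\quad\Longrightarrow\quad
\lim_\pi\max_{I\in\pi}f(I)=0.
\end{equation}

\subsection{Free products}\label{subsec:free}

A $W^*$-probability space $(\CM,\phi)$ is a von Neumann algebra with a faithful
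normal state, not necessarily tracial. We let $\CM$ act on its GNS space $\CH$
with cyclic vector $\Omega$, and we write $\CM^\circ=\ker\phi$. Inner products
are linear in the first variable. The modular objects are denoted by $\Delta$,
$J$ and $\sigma_t$. We use two standard facts (see \cite{Ta03}). First, a bounded
net $(x_i)$ in $\CM$ for which $x_i\Omega$ converges is strongly convergent in
$\CM$. Second, a $\sigma$-invariant von Neumann subalgebra is determined by the
closure of its orbit of $\Omega$.

Suppose that $\CM$ is generated by freely independent von Neumann subalgebras
$\CM_i$. Then $(\CM,\phi)$ is their reduced free product \cite{VDN}. Each $\CM_i$
is $\sigma$-invariant and is the range of a $\phi$-preserving conditional
expectation. With $\CH_i$ the closure of $\CM_i^\circ\Omega$, we have
\begin{equation}\label{eq:words}
\CH=\bigoplus_w\CH_w,\qquad
\CH_{(i_1,\dots,i_n)}=\CH_{i_1}\otimes\cdots\otimes\CH_{i_n}.
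\end{equation}
Here $w$ runs through the \emph{reduced words}, meaning that $i_k\ne i_{k+1}$,
and the empty word corresponds to $\C\Omega$. For $a_k\in\CM_{i_k}^\circ$ the
vector $a_1\Omega\otimes\cdots\otimes a_n\Omega$ is $a_1\cdots a_n\Omega$.
Finitely many elements $a_i\in\CM_i^\circ$ satisfy Voiculescu's inequality (see
\cite{Vo98,RX})
\begin{equation}\label{eq:Voi}
\Big\|\sum_ia_i\Big\|\le\max_i\|a_i\|+\Big(\sum_i\|a_i\Omega\|^2\Big)^{1/2}
+\Big(\sum_i\|a_i^*\Omega\|^2\Big)^{1/2}.
\end{equation}

\subsection{Free Gaussian and free Poisson algebras}\label{subsec:Fock}

On the full Fock space $\CF(\CK)$ over a Hilbert space $\CK$, let $\ell(\xi)$ be
the left creation operator. For $T\in B(\CK)$ let $\Lambda(T)$ be the operator
which kills the vacuum and applies $T$ to the first tensor factor. Operators
$Y_j=\ell(\xi_j)+\ell(\eta_j)^*+\Lambda(T_j)$ are centered in the vacuum state,
and their free cumulants are (see \cite[Lecture~13]{NS})
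\begin{equation}\label{eq:Fockcum}
\kappa_n(Y_1,\dots,Y_n)=\ip{T_2\cdots T_{n-1}\xi_n}{\eta_1},\qquad(n\ge2).
\end{equation}

Let $K\subseteq\CK$ be a \emph{standard subspace}, i.e.\ a closed real subspace
such that $K\cap iK=\{0\}$ and $K+iK$ is dense. The operators
$s(\xi)=\ell(\xi)+\ell(\xi)^*$, $\xi\in K$, generate Shlyakhtenko's free
Araki-Woods algebra $\Gamma(K)$ \cite{Sh97}. If the inner product is real on $K$,
then $\Gamma(K)\cong L(\F_{\dim K})$.

Next let $\psi$ be a normal, semifinite, faithful weight on a von Neumann algebra
$\CN$. Put $\GA_\psi=\{x\in\CN\mid\psi(x^*x)+\psi(xx^*)<\infty\}$, and write
$\hat x$ for the image of $x$ in $L^2(\CN,\psi)$. The operators
\[
Y(x)=\ell(\hat x)+\ell(\widehat{x^*})^*+\Lambda(x),\qquad(x\in\GA_\psi),
\]
generate Yang's free Poisson algebra $\Gamma(\CN,\psi)$ \cite{Ya25}. For
$\CN=L^\infty(X\times\R,F)$ the operators $Y(1_A)+F(A)$ form the free Poisson
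random measure of \cite[Section~6]{CLT}.

In both cases the vacuum is cyclic and separating. On the one-particle space its
Tomita operator is the closure of $\xi+i\eta\mapsto\xi-i\eta$ $(\xi,\eta\in K)$,
respectively of $\hat x\mapsto\widehat{x^*}$ (see \cite{Sh97,Ya25}). By
\eqref{eq:Fockcum} both constructions turn direct sums into free products.

\section{Free factorizations}\label{sec:FF}

\begin{definition}\label{def:FF}
Let $\CE$ be a ring of subsets of $X$. A \emph{free factorization} of
$(\CM,\phi)$ over $\CE$ is a family $\{\CM_E\mid E\in\CE\}$ of unital von Neumann
subalgebras of $\CM$ such that:
\begin{enumerate}[(a)]
\item $\CM_\emptyset=\C1$, and the algebras $\CM_E$ together generate $\CM$.
\item For disjoint $E,F$ in $\CE$ the algebras $\CM_E$ and $\CM_F$ are freely
independent and generate $\CM_{E\cup F}$.
\end{enumerate}
It is \emph{countably additive} if in addition $\CM_E=\bigvee_n\CM_{E_n}$
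whenever $E_n\uparrow E$ in $\CE$.
\end{definition}

\begin{remarks}\label{rem:basic}
(1) A \emph{finitely additive free random measure} \cite[Definition~3.1]{CLT} is
an additive family $T(E)$ of selfadjoint operators, affiliated with a tracial
$W^*$-probability space, which are free for disjoint sets. It is a \emph{free
L\'evy basis} if moreover each $T(E)$ is freely infinitely divisible, and
$T(E_n)\to0$ in distribution when $E_n\downarrow\emptyset$. Each such family
gives a free factorization, in which $\CM_E$ is generated by the $T(F)$ with
$F\subseteq E$ (cf.\ \cite[Lemma~3.4]{CLT}).

(2) If $X\notin\CE$, we put
$\CM_{X\setminus E}=\bigvee\{\CM_F\mid F\in\CE,\ F\cap E=\emptyset\}$ for
$E\in\CE$. This extends the factorization to the algebra of sets generated by
$\CE$. All notions below refer to this extension, so we may regard $\CE$ as an
algebra. Every partition $\pi$ then gives a free product decomposition
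$\CM=\bigfree_{I\in\pi}\CM_I$. The $\phi$-preserving conditional expectation onto
$\CM_E$ is denoted by $\EE_E$, and we abbreviate $x_E=\EE_E(x)$.

(3) The \emph{atom} at an ultrafilter $\omega$ is
$\CM_\omega=\bigcap_{E\in\omega}\CM_E$. The factorization is \emph{atomless} if
all atoms equal $\C1$. Ultrafilters appear only because no continuity is assumed.
Indeed, in the countably additive case, if $E_n\in\omega$ and
$E_n\downarrow\emptyset$, then $\CM_\omega$ is free from
$\bigvee_n\CM_{X\setminus E_n}=\CM$ and hence trivial. On a standard Borel space
the atoms of a countably additive factorization therefore sit at points.
\end{remarks}

\begin{definition}
An element $a$ of $\CM^\circ$ is \emph{additive} if $a=\sum_{I\in\pi}a_I$ for
every partition $\pi$. The space of additive elements is denoted by $\CA$. The
factorization is \emph{linearizable} if $\CA$ generates $\CM$, and it is
\emph{black} if $\CA=\{0\}$ and $\CM\ne\C1$.
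\end{definition}

\begin{example}\label{ex:model}
Call a finitely additive projection valued map $q$ on $\CE$, with $q(X)=1$,
\emph{diffuse} if $\bigwedge_{E\in\omega}q(E)=0$ for every ultrafilter $\omega$.
A \emph{characteristic triplet} consists of the following data:
\begin{enumerate}[(a)]
\item a $W^*$-probability space $(\CM_\omega,\phi_\omega)$ for each ultrafilter
$\omega$;
\item a standard subspace $K\subseteq\CK$ and a diffuse map
$q\colon\CE\to B(\CK)$ with $q(E)K\subseteq K$;
\item a von Neumann algebra $\CN$, a normal, semifinite, faithful weight $\psi$
on $\CN$, and a diffuse map $z$ from $\CE$ into the center of $\CN$.
\end{enumerate}
Any of these may be trivial. Formula \eqref{eq:intro} then defines a free
factorization. It is linearizable, because the elements of $\CM_\omega^\circ$ and
the operators $s(\xi)$ and $Y(x)$ are additive.
\end{example}

The first two main results say that over a $\delta$-ring there are no other
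examples.

\begin{theorem}\label{thm:rigid}
Every free factorization over a $\delta$-ring is linearizable.
\end{theorem}

\begin{theorem}\label{thm:LI}
Every linearizable free factorization is isomorphic to the factorization
\eqref{eq:intro} associated with a characteristic triplet, by a state preserving
isomorphism which respects each $\CM_E$. The triplet is unique up to isomorphism.
\end{theorem}

\begin{corollary}\label{cor:Feldman}
\begin{enumerate}[(i)]
\item A free factorization over an algebra $\CE$ is linearizable if and only if
it extends to a free factorization over some $\sigma$-algebra which contains
$\CE$ as a Boolean subalgebra. The extension can then be chosen countably
additive.
\item If $\phi$ is a trace, then every atomless, countably additive free
factorization over a $\delta$-ring is generated by a family of free L\'evy bases
consisting of bounded operators.
\end{enumerate}
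\end{corollary}

\begin{remark}\label{rem:tensor}
Theorem~\ref{thm:rigid} fails for classical independence. Let $G$ be the discrete
abelian group of Borel subsets of $[0,1]$ modulo null sets, under symmetric
difference, and let $G_E$ be the subgroup of subsets of $E$. The abelian algebras
$L(G_E)$ form a tensor factorization over the Borel $\sigma$-algebra. If a
partition splits $F\in G$ into two non-null parts, then the group element $F$ is
orthogonal to $L(G_I)$ for every cell $I$. So $0$ is the only centered additive
element.
\end{remark}

The last main result shows that the $\delta$-ring is needed, even in the presence
of continuity and of a large symmetry group. For $D\subseteq\R^d$ let $D^r$ be
the open $r$-neighborhood of $D$, and let $|D|$ be its Lebesgue measure. Let
$\CJ$ be the algebra of Borel sets $E$ such that $|(\partial E)^r|=O(r^a)$ as
$r\downarrow0$, for some $a>0$. It contains all bounded Lipschitz domains.

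\begin{theorem}\label{thm:black}
Let $d\ge1$, and let $\CM=\Gamma(L^2(\R^d;\R^2))\cong L(\F_\infty)$, with its
natural action $\theta$ of the isometry group of $\R^d$. There exists a free
factorization of $(\CM,\tau)$ over $\CJ$ with the following properties:
\begin{enumerate}[(i)]
\item $\theta_g(\CM_E)=\CM_{gE}$ for every isometry $g$ and every $E$ in $\CJ$.
\item $\CM_E=\bigvee_n\CM_{E_n}$ whenever $E_n\uparrow E$ and all these sets are
open members of $\CJ$.
\item The factorization is black. Moreover, if $T$ is a finitely additive free
random measure, possibly unbounded, such that each $T(E)$ is affiliated with
$\CM_E$, then every $T(E)$ is a scalar.
\end{enumerate}
\end{theorem}

\section{Word length and additive elements}\label{sec:length}

In this section and the next we fix a free factorization over an algebra $\CE$.
Let $\CH_E$ be the closure of $\CM_E^\circ\Omega$. Each partition $\pi$ gives a
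decomposition \eqref{eq:words}, indexed by the reduced words in the cells of
$\pi$.

Suppose that $\pi'$ refines $\pi$. A reduced $\pi'$-word has a \emph{reduction}
to $\pi$: replace each letter by the cell of $\pi$ containing it, and merge equal
neighbors. Applying \eqref{eq:words} inside each $\CM_I$, we see that $\CH_w$ is
the sum of the spaces $\CH_{w'}$ for which $w'$ reduces to $w$. Any two
partitions have a common refinement. Hence the projections onto all the spaces
$\CH_w$, for all partitions, generate an abelian von Neumann algebra $\CD$. In
particular $\EE_E\EE_F=\EE_{E\cap F}$.

Let $L_\pi$ be the operator which multiplies $\CH_w$ by the length of $w$. It
increases under refinement. So the projections $1_{[0,n]}(L_\pi)$ decrease to a
projection $P_{\le n}\in\CD$. Likewise the projections $P^\pi$ onto
$\bigoplus_{I\in\pi}\CH_I$ decrease to a projection $P$. We call $P\CH$ the
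\emph{first chaos}. Note that $\CA=\{a\in\CM\mid a\Omega\in P\CH\}$.

\begin{lemma}\label{lem:Phi}
For $x\in\CM$ the elements $\Phi_\pi(x)=\sum_{I\in\pi}(x_I-\phi(x))$ have norm at
most $4\|x\|$, and they converge strongly to an element $\Phi(x)$ of $\CA$ with
$\Phi(x)\Omega=Px\Omega$. The map $\Phi$ commutes with the adjoint, with
$\sigma_t$ and with every $\EE_E$. In particular $(\CA\cap\CM_E)\Omega$ is dense
in $P\CH_E$.
\end{lemma}

\begin{proof}
We have $\Phi_\pi(x)\Omega=P^\pi x\Omega$ and $\Phi_\pi(x)^*=\Phi_\pi(x^*)$. So
the three terms on the right of \eqref{eq:Voi} are at most $2\|x\|$, $\|x\|$ and
$\|x\|$. As $P^\pi x\Omega\to Px\Omega$, the net converges strongly. The
commutation relations hold for each $\Phi_\pi$ and pass to the limit.
\end{proof}

\begin{lemma}\label{lem:length}
The factorization is linearizable if and only if $P_{\le n}\uparrow1$. In that
case each $\CM_E$ is generated by $\CA\cap\CM_E$.
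\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n\in\CA$. For every $\pi$ the product $a_1\cdots a_n$ is a sum
of products of $n$ elements from the algebras $\CM_I$. Hence
$a_1\cdots a_n\Omega\in P_{\le n}\CH$, which proves one implication.

Assume that $P_{\le n}\uparrow1$. The algebra generated by $\CA\cap\CM_E$ is
$\sigma$-invariant. It therefore suffices to show that the closure of its orbit
of $\Omega$ contains each $\xi\in\CH_E$ in the range of $P_{\le n}-P_{\le n-1}$,
$n\ge1$. For such a vector $\xi=\lim_\pi1_{\{n\}}(L_\pi)\xi$, and we may use only
partitions in which $E$ is a union of cells. So it is enough to treat the
component $\eta$ of $\xi$ in $\CH_w$, where $w=(I_1,\dots,I_n)$ and
$I_k\subseteq E$.

We still have $P_{\le n}\eta=\eta$. For a refinement $\pi'$ of $\pi$, the length
$L_{\pi'}$ on $\CH_{I_1}\otimes\cdots\otimes\CH_{I_n}$ is the sum of the lengths
in the $n$ factors, and each of these is at least $1$. Thus
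$\eta=(P^{\pi'})^{\otimes n}\eta$. In the limit we get
$\eta\in P\CH_{I_1}\otimes\cdots\otimes P\CH_{I_n}$. By Lemma~\ref{lem:Phi} this
space is spanned by the vectors $a_1\cdots a_n\Omega$ with
$a_k\in\CA\cap\CM_{I_k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The algebra $\CM$ is generated by the algebras $\CM_E$ with $E$ in the
$\delta$-ring. An additive element for the factorization restricted to the
subsets of $E$ is additive for the whole factorization. We may therefore assume
that $\CE$ is a $\sigma$-algebra.

Suppose that the theorem fails. By Lemma~\ref{lem:length} there is a unit vector
$\xi$ with $P_{\le n}\xi=0$ for all $n$. Its vector state on $\CD$ is represented
by a probability space $(\Sigma,\PP)$. On this space each partition $\pi$
determines a random reduced word $w_\pi$, which is finite and satisfies
\[
\PP(w_\pi=w)=\|\text{component of $\xi$ in }\CH_w\|^2 .
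\]
If $\pi'$ refines $\pi$, then $w_{\pi'}$ reduces to $w_\pi$ almost surely. Only
countably many of these almost sure relations will be used.

\emph{Step 1: infinitely many letters occur.} Choose successively finer
partitions $\pi_n$ such that $w_{\pi_n}$ has length at most $n$ with probability
at most $2^{-n}$. Then the length of $w_{\pi_n}$ tends to infinity almost surely.
Let $\CE_0$ be the algebra generated by the cells of all the $\pi_n$. For
$C\in\CE_0$ and large $n$, let $k_n(C)$ be the number of different cells
contained in $C$ which occur in $w_{\pi_n}$. This number increases with $n$. Its
limit $k(C)\in\{0,1,\dots,\infty\}$ is a finitely additive function of $C$.

If $k_{n+1}(X)=k_n(X)$, then different letters of $w_{\pi_{n+1}}$ lie in
different cells of $\pi_n$. Nothing is then merged in the reduction, and the two
words have the same length. It follows that $k(X)=\infty$ almost surely.

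\emph{Step 2: a disjoint sequence of sets which all occur.} We construct disjoint
sets $C_1,C_2,\dots$ in $\CE_0$ such that, with
$R_m=X\setminus(C_1\cup\dots\cup C_m)$, each of the events
\[
\Sigma_m=\{k(C_1)\ge1,\ \dots,\ k(C_m)\ge1,\ k(R_m)=\infty\}
\]
has probability greater than $\frac12$. The case $m=0$ is Step~1.

Given $C_1,\dots,C_m$, fix $p\in(0,\PP(\Sigma_m)-\frac12)$. For large $n$, select
each cell of $\pi_n$ contained in $R_m$ independently with probability $p$, and
let $C_{m+1}$ be the union of the selected cells. Consider a point of $\Sigma_m$.
At least one cell $I\subseteq R_m$ has $k(I)=\infty$, so $k(R_{m+1})<\infty$ has
probability at most $p$ under the selection. The event $k(C_{m+1})=0$ has
probability $(1-p)^{k_n(R_m)}$. The average of $\PP(\Sigma_{m+1})$ over the
selections is therefore at least
\[
\PP(\Sigma_m)-p-\int_{\Sigma_m}(1-p)^{k_n(R_m)}\,d\PP .
\]
The integral tends to $0$ as $n\to\infty$. So for large $n$ some selection gives
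$\PP(\Sigma_{m+1})>\frac12$. The events $\Sigma_m$ decrease, and their
intersection $\Sigma_\infty$ has probability at least $\frac12$.

\emph{Step 3: one set with infinitely many alternations.} Put
$\rho_m=\{C_1,\dots,C_m,R_m\}$. On $\Sigma_\infty$ each of $C_1,\dots,C_m$ occurs
in $w_{\rho_m}$. List these letters in the order of their first occurrence as
$C_{j_1},\dots,C_{j_m}$. For $A\subseteq\N$ put
\[
V_m(A)=\#\{i<m\mid1_A(j_i)\ne1_A(j_{i+1})\}.
\]
This is a jointly measurable function of $A$ and the point of $\Sigma_\infty$. If
$A$ is chosen by fair coin tossing, then at each point of $\Sigma_\infty$ the
variable $V_m(A)$ is binomial with parameters $m-1$ and $\frac12$. By the
Borel-Cantelli lemma $V_m(A)\to\infty$ for almost every $A$. Fubini's theorem now
provides a single set $A$ such that $V_m(A)\to\infty$ almost surely on
$\Sigma_\infty$.

Since $\CE$ is a $\sigma$-algebra, it contains $E=\bigcup_{j\in A}C_j$. Consider
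the word of the partition $\{C_1,\dots,C_m,R_m\cap E,R_m\setminus E\}$. It reduces
to $w_{\rho_m}$, so on $\Sigma_\infty$ it contains $C_{j_1},\dots,C_{j_m}$ as a
subsequence. It also reduces to $w_{\{E,X\setminus E\}}$, and hence the latter
word has length at least $V_m(A)$. This holds for every $m$, almost surely on
$\Sigma_\infty$. But $w_{\{E,X\setminus E\}}$ is a finite word, which is a
contradiction.
\end{proof}

\section{The L\'evy-It\^o decomposition for free factorizations}\label{sec:LI}

We begin by separating the atoms. For $x\in\CM$ and an ultrafilter $\omega$, the
net $(x_E)_{E\in\omega}$ is bounded, and the projections implementing the $\EE_E$
decrease. So the net converges strongly to an element $x_\omega$, the conditional
expectation of $x$ onto $\CM_\omega$. Exactly one cell of each partition belongs
to $\omega$, and therefore $\CM_\omega^\circ\subseteq\CA$. We put
\[
\CH_\omega=\bigcap_{E\in\omega}\CH_E=\overline{\CM_\omega^\circ\Omega},\qquad
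\CA_c=\{a\in\CA\mid a_\omega=0\text{ for all }\omega\}.
\]
Let $\CM_c$ be the von Neumann algebra generated by $\CA_c$. By
\eqref{eq:compact},
\begin{equation}\label{eq:null}
\lim_\pi\max_{I\in\pi}\big(\|a_I\Omega\|+\|a_I^*\Omega\|\big)=0,\qquad(a\in\CA_c).
\end{equation}

\begin{lemma}\label{lem:atoms}
The atoms $\CM_\omega$ and the algebra $\CM_c$ are freely independent. For
$a\in\CA$ the sum $\sum_\omega a_\omega$ converges strongly, and
$a-\sum_\omega a_\omega\in\CA_c$.
\end{lemma}

\begin{proof}
Distinct ultrafilters $\omega_1,\dots,\omega_n$ contain disjoint sets
$E_1,\dots,E_n$. Let $R$ be the complement of their union. Then
$\CM_{\omega_1},\dots,\CM_{\omega_n},\CM_R$ are free. As the $E_j$ decrease along
the $\omega_j$, the elements $a_R=a-\sum_ja_{E_j}$ converge strongly and
boundedly to $a$, for each $a\in\CA_c$. This proves the first assertion. For
$a\in\CA$ the vectors $a_\omega\Omega$ are the components of $a\Omega$ in the
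orthogonal spaces $\CH_\omega$, and similarly for $a^*$. By \eqref{eq:Voi} the
finite partial sums of $\sum_\omega a_\omega$ have norm at most $3\|a\|$. The
second assertion follows.
\end{proof}

Consequently $\CA_c\Omega$ is dense in
$\CH_c:=P\CH\ominus\bigoplus_\omega\CH_\omega$. For $a\in\CA$ put
$\lambda_\pi(a)=P^\pi aP^\pi$. If $\xi\in\CH_I$, and $I'\ne I$ is another cell,
then $a_{I'}\xi$ has length two. Hence
\begin{equation}\label{eq:lambda}
\lambda_\pi(a)\xi=a_I\xi-\ip{a_I\xi}{\Omega}\Omega\in\CH_I,
\qquad(I\in\pi,\ \xi\in\CH_I).
\end{equation}
The strong limit $PaP$ therefore commutes with the projection onto each $\CH_E$.
It thus preserves each $\CH_\omega$, and also $\CH_c$. For $a\in\CA_c$ we denote
its restriction to $\CH_c$ by $\lambda(a)$. Let $Q_E$ be the projection of
$\CH_c$ onto $\CH_c\cap\CH_E$. Then
\begin{equation}\label{eq:local}
\lambda(a)^*=\lambda(a^*),\qquad\lambda(a_E)=Q_E\lambda(a)=\lambda(a)Q_E .
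\end{equation}
For $a,b\in\CA_c$ we define $a\cdot b=\Phi(ab)$. Since
$(a\cdot b)\Omega=\lambda(a)b\Omega\in\CH_c$, this element belongs to $\CA_c$.
Moreover $(a\cdot b)^*=b^*\cdot a^*$.

\begin{lemma}\label{lem:Fock}
\begin{enumerate}[(i)]
\item $\lambda(a\cdot b)=\lambda(a)\lambda(b)$ for all $a,b$ in $\CA_c$.
\item There is a faithful normal representation of $\CM_c$ on $\CF(\CH_c)$ which
carries $\phi$ to the vacuum state and is given by
\[
a\longmapsto\ell(a\Omega)+\ell(a^*\Omega)^*+\Lambda(\lambda(a)),\qquad(a\in\CA_c).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By freeness $\Phi_\pi(ab)=\sum_I(a_Ib_I-\phi(a_Ib_I))$. As in
\eqref{eq:lambda}, the operator
$P^\pi\Phi_\pi(ab)P^\pi-\lambda_\pi(a)\lambda_\pi(b)$ preserves each $\CH_I$,
where it acts by
\[
\xi\longmapsto\ip{\xi}{b_I^*\Omega}\,a_I\Omega-\phi(a_Ib_I)\,\xi .
\]
Its norm tends to $0$ by \eqref{eq:null}. Taking strong limits gives (i).

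(ii) Fix $a_1,\dots,a_n\in\CA_c$ with $n\ge2$, and put
$m_I=\sum_j(\|a_{j,I}\Omega\|^2+\|a_{j,I}^*\Omega\|^2)$. Then $\sum_Im_I$ is
bounded independently of $\pi$, and $\max_Im_I\to0$. Every joint moment of order
between $1$ and $n$ of the centered variables $a_{j,I}$ is $O(m_I)$, with a
constant depending only on $n$ and the norms $\|a_j\|$. By the moment-cumulant
formula and by \eqref{eq:lambda}, both
\[
\kappa_n(a_{1,I},\dots,a_{n,I})\quad\text{and}\quad
\ip{\lambda_\pi(a_2)\cdots\lambda_\pi(a_{n-1})a_{n,I}\Omega}{a_{1,I}^*\Omega}
\]
differ from $\phi(a_{1,I}\cdots a_{n,I})$ by sums of products of at least two such
moments. They thus differ from each other by $O(m_I^2)$. We sum over $I$, using
that mixed cumulants of free variables vanish, and pass to the limit in $\pi$.
The result is
\begin{equation}\label{eq:cum}
\kappa_n(a_1,\dots,a_n)=\ip{\lambda(a_2)\cdots\lambda(a_{n-1})a_n\Omega}{a_1^*\Omega}.
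\end{equation}
By \eqref{eq:Fockcum} the proposed Fock space operators have the same joint
$*$-distribution as the elements of $\CA_c$. An induction on the tensor degree
shows that the vacuum is cyclic for them. They therefore realize the GNS
representation of $(\CM_c,\phi)$, which is faithful.
\end{proof}

Let $p$ be the projection onto the closed span of $\lambda(\CA_c)\CH_c$. It
commutes with $\lambda(\CA_c)$, with each $Q_E$ and with $\Delta^{it}$. Put
\[
\CA_G=\{a\in\CA_c\mid pa\Omega=0\},\qquad\CA_P=\{a\in\CA_c\mid pa\Omega=a\Omega\}.
\]

\begin{lemma}\label{lem:split}
We have $\CA_c=\CA_G\oplus\CA_P$. Both summands are selfadjoint, and
$\CA_G=\ker\lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Fock}(i) the set $\lambda(\CA_c)$ is a $*$-algebra. Kaplansky's
density theorem gives selfadjoint elements $e_i\in\CA_c$ such that
$\|\lambda(e_i)\|\le1$ and $\lambda(e_i)\to p$ strongly. Put
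\[
f_i=\frac{\int_\R e^{-t^2}\sigma_t(e_i)\,dt}{\int_\R e^{-t^2}\,dt}\in\CA_c .
\]
These elements are selfadjoint and analytic for $\sigma$. They satisfy
$\|\lambda(f_i)\|\le1$ and $\|\lambda(\sigma_{i/2}(f_i))\|\le e^{1/4}$, where the
$i$ in $\sigma_{i/2}$ is the imaginary unit. Also $\lambda(f_i)\to p$ strongly,
since bounded strong convergence is uniform on compact sets of vectors.

Let $a\in\CA_c$, and put $b_i=f_i\cdot a$. Then $b_i\Omega\to pa\Omega$, and
$\lambda(b_i)\to\lambda(a)$ boundedly. The conjugation $J$ preserves every
$\CH_E$, and hence also $P\CH$ and $\CH_c$. From the identity
$xy\Omega=J\sigma_{i/2}(y)^*Jx\Omega$, valid for analytic $y$, we obtain
\[
b_i^*\Omega=\lambda(a^*)f_i\Omega=J\lambda(\sigma_{i/2}(f_i))^*Ja^*\Omega .
\]
The last expression is bounded in $i$. By Lemma~\ref{lem:Fock}(ii),
\[
\|b_i\|\le\|b_i\Omega\|+\|b_i^*\Omega\|+\|\lambda(b_i)\|,
\]
so the net $(b_i)$ is bounded. It thus converges strongly to some $b\in\CA_P$
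with $b\Omega=pa\Omega$ and $\lambda(b)=\lambda(a)$. This proves the direct sum
decomposition.

The vector $b^*\Omega$ is the weak limit of $\lambda(a^*)f_i\Omega$, so
$b^*\in\CA_P$. Taking $a\in\CA_P$ shows that $\CA_P$ is selfadjoint. If
$\lambda(a)=0$, the same formula gives $b=0$, and so $a\in\CA_G$. If conversely
$a\in\CA_G$, then $b=0$ and $\lambda(a)=\lambda(b)=0$. Hence
$\CA_G=\ker\lambda$, which is selfadjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LI}]
\emph{Existence.} By Lemma~\ref{lem:split} and \eqref{eq:cum}, all mixed cumulants
of $\CA_G$ and $\CA_P$ vanish. So these spaces generate free subalgebras.

Put $\CK=(1-p)\CH_c$ and $q(E)=Q_E|_\CK$, and let $K$ be the closure of
$\{a\Omega\mid a=a^*\in\CA_G\}$. The space $K+iK$ is dense in $\CK$. Also
$K\cap iK=\{0\}$, since $K$ is fixed pointwise by the Tomita operator. Clearly
$q(E)K\subseteq K$. By Lemma~\ref{lem:Fock}(ii) the space $\CA_G\cap\CM_E$
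generates $\Gamma(q(E)K)$.

With the product $a\cdot b$, the involution $a^*$ and the inner product
$\phi(b^*a)$, the space $\CA_P$ is a left Hilbert algebra with completion
$p\CH_c$. Indeed, left multiplication is the bounded $*$-representation
$\lambda$, and products span a dense subspace by the definition of $p$. The
involution is closable, being a restriction of the Tomita operator of $\CM$. Let
$\CN$ be the von Neumann algebra generated by $\lambda(\CA_P)$ on $p\CH_c$, and
let $\psi$ be its canonical weight \cite[Section~VII.2]{Ta03}. Then
$p\CH_c=L^2(\CN,\psi)$.

By \cite[Theorem~VI.1.26]{Ta03}, each $x\in\GA_\psi$ can be approximated by a
sequence $a_n\in\CA_P$ in the sense that $a_n\Omega\to\hat x$,
$a_n^*\Omega\to\widehat{x^*}$, and $\lambda(a_n)\to x$ strongly and boundedly.
The corresponding Fock space operators converge strongly to $Y(x)$. So $\CA_P$
generates $\Gamma(\CN,\psi)$. By \eqref{eq:local} the projection
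$z(E)=Q_E|_{p\CH_c}$ commutes with $\CN$, and it is the strong limit of the
operators $\lambda((f_i)_E)\in\CN$. It is therefore central, and $\CA_P\cap\CM_E$
generates $\Gamma(z(E)\CN,\psi)$.

The maps $q$ and $z$ are diffuse, because $\CH_c$ is orthogonal to every
$\CH_\omega$. The decompositions in Lemmas~\ref{lem:atoms} and~\ref{lem:split}
commute with $\EE_E$, and $\CM_E$ is generated by $\CA\cap\CM_E$ by
Lemma~\ref{lem:length}. This establishes \eqref{eq:intro}.

\emph{Uniqueness.} The construction above depends only on the factorization. So
it suffices to check that it returns the given triplet when it is applied to
Example~\ref{ex:model}. Put $\CH_0=\CK\oplus L^2(\CN,\psi)$. Let $Q_E$ act on
$\CH_0$ as $q(E)\oplus z(E)$, and on $\overline{\CM_\omega^\circ\Omega}$ as $1$ or
$0$ according as $E\in\omega$ or not. The space $\CH\ominus\C\Omega$ is the sum
of all tensor products of these spaces in which no atomic factor is adjacent to
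itself. On a product with $n$ factors, $P^\pi$ acts as $\sum_IQ_I^{\otimes n}$.

If $n\ge2$, the product involves either $\CH_0$ or two different ultrafilters.
In both cases $P^\pi$ tends strongly to $0$ on it, in the first case by
\eqref{eq:compact}. So the first chaos is the sum of the terms with $n=1$, and we
recover the atoms, the space $\CH_c=\CH_0$ and the projections $Q_E$. Next,
$\lambda(s(\xi))=0$ and $\lambda(Y(x))=0\oplus x$. Hence $s(\xi)\in\CA_G$ and
$Y(x)\in\CA_P$, which forces $p\CH_c=L^2(\CN,\psi)$. By
Subsection~\ref{subsec:Fock}, the spaces $K+iK$ and $\GA_\psi$ are cores for the
Tomita operator on the two summands. The construction therefore returns $K$ and
a left Hilbert algebra equivalent to $\GA_\psi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Feldman}]
(i) An extension to a $\sigma$-algebra is linearizable by
Theorem~\ref{thm:rigid}, and its additive elements are additive over $\CE$.
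Conversely, consider a linearizable factorization. The maps $q$ and $z$ of its
triplet define representations of the continuous functions on the Stone space.
They thus extend to spectral measures on its Borel sets. The extension of $q$
still preserves $K$, and that of $z$ is still central. Formula \eqref{eq:intro},
with the first free product taken over the ultrafilters in the given Borel set,
is then a countably additive extension.

(ii) Let $a=a^*\in\CA=\CA_c$. The family $E\mapsto a_E$ is additive, and it is
free on disjoint sets. If $E_n\downarrow\emptyset$, countable additivity gives
$a_{E_1\setminus E_n}\to a_{E_1}$, so that $a_{E_n}\to0$. By \eqref{eq:cum} the
cumulants $\kappa_{n+2}(a_E)$, $n\ge0$, are the moments of a finite, compactly
supported measure. Hence $a_E$ is freely infinitely divisible
\cite[Lecture~13]{NS}. These free L\'evy bases generate the factorization by
Theorem~\ref{thm:rigid} and Lemma~\ref{lem:length}.
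\end{proof}

\section{A characterization of free group factors}\label{sec:FGF}

A II$_1$ factor is \emph{solid} if the relative commutant of every diffuse von
Neumann subalgebra is amenable. Ozawa \cite{Oz04} proved that the factors of
hyperbolic groups are solid, and the property passes to subfactors. We write
$L(\F_r)$ for the interpolated free group factors \cite{Dy94}.

\begin{theorem}\label{thm:FGF}
For a II$_1$ factor $\CM$ with separable predual the following are equivalent:
\begin{enumerate}[(i)]
\item $\CM\cong L(\F_r)$ for some $r$ in $[2,\infty]$.
\item $\CM$ is solid, and $(\CM,\tau)$ admits an atomless free factorization over
a $\sigma$-algebra.
\end{enumerate}
\end{theorem}

By \cite{OA26} the factors in (i) are all isomorphic, so that (ii) singles out
one factor. That result is not used in the proof. We need the following
description of free Poisson algebras. For finite weights see also \cite{Ya25}.

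\begin{lemma}\label{lem:Poisson}
Let $(\CQ,\tau)$ be a tracial $W^*$-probability space.
\begin{enumerate}[(i)]
\item $\Gamma(\CQ,\tau)\cong\CQ*L(\Z)$, and
$\Gamma(\CQ\mathbin{\bar\otimes}B(\ell^2),\tau\otimes\mathrm{Tr})\cong\CQ*L(\F_\infty)$.
\item For $0<\alpha<1$ we have $\Gamma(\CQ,\alpha\tau)\cong(\CQ*L(\Z))\oplus\C$,
where the two summands have weights $\alpha$ and $1-\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $c_1,c_2,\dots$ be free circular elements which are free from $\CQ$. The
formula for cumulants with products as entries \cite[Theorem~11.12]{NS} gives
\[
\kappa_n(c_{i_1}^*a_1c_{j_1},\dots,c_{i_n}^*a_nc_{j_n})
=\tau(a_1\cdots a_n)\,\delta_{j_1i_2}\delta_{j_2i_3}\cdots\delta_{j_ni_1},
\qquad(a_k\in\CQ).
\]
So the elements $c_i^*ac_j$ have the same joint distribution as the generators
$Y(a\otimes e_{ij})+\tau(a)\delta_{ij}$. In the polar decompositions $c_j=u_jb_j$
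the $u_j$ are Haar unitaries, the $b_j$ have no atoms, and all of them are free
\cite{VDN}. The algebra generated by the $c_i^*ac_j$ is therefore generated by
the free family consisting of $u_1^*\CQ u_1$, the $b_j$, and the $u_1^*u_j$ with
$j\ne1$. Using one index, or infinitely many, we obtain the two isomorphisms.

(ii) Give $\CQ\oplus\C$ the weights $\alpha$ and $1-\alpha$. Let $e$ be the unit
of $\CQ$, and let $c$ be circular and free from $\CQ\oplus\C$. As above,
$\Gamma(\CQ,\alpha\tau)$ is generated by $c^*\CQ c$. Write $ec=bv$ with
$b=(ecc^*e)^{1/2}$ and $v$ a partial isometry. In the corner of $e$, the element
$b^2$ is free from $\CQ$, and it is a multiple of a free Poisson variable of rate
$1/\alpha$ \cite[Lecture~14]{NS}. In particular it has no atoms, and $vv^*=e$.
The generated algebra is thus $v^*W^*(b,\CQ)v\oplus\C(1-v^*v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FGF}]
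Assume (ii). By Theorems~\ref{thm:rigid} and~\ref{thm:LI} we have
$\CM\cong\Gamma(K)*\Gamma(\CN,\psi)$. Since $\tau$ is a trace, the inner product
is real on $K$, and $\psi$ is a trace. As $q$ is diffuse, $\Gamma(K)$ is $\C$ or
$L(\F_\infty)$. The center of $\CN$ is diffuse, since a minimal central projection
would lie below $z(E)$ for all $E$ in some ultrafilter.

We decompose $\CN$ centrally. On the finite part $\psi$ is semifinite on the
center. So this part is a sum of algebras of trace $1$ and at most one algebra of
trace $\alpha<1$. In any non-zero central summand of the properly infinite part,
choose a non-zero projection of finite trace. Cut it by a central projection so
that its trace is $1/k$ for some $k\in\N$, and let $e$ be a sum of $k$ orthogonal
copies of it. Then $\psi(e)=1$, and the summand of $\CN$ given by the central
support of $e$ is $e\CN e\mathbin{\bar\otimes}B(\ell^2)$. By maximality the
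properly infinite part is a sum of algebras of this form.

By Lemma~\ref{lem:Poisson}, $\Gamma(\CN,\psi)$ is thus a countable free product of
algebras $\CQ*L(\Z)$ and $\CQ*L(\F_\infty)$ and at most one algebra
$(\CQ*L(\Z))\oplus\C$. Each $\CQ$ that occurs is a corner of $\CN$, so it has
diffuse center. It also embeds in a corner of $\CM$. Adding to its center a
diffuse abelian algebra in the complementary corner, we see from solidity that
$\CQ$ is amenable. It is then hyperfinite by \cite{Co76}.

We now use two results of Dykema \cite{Dy93,Dy94}. First,
$\CQ*L(\Z)\cong L(\F_2)$ for every separable, diffuse, hyperfinite $\CQ$. Second,
\[
\big(L(\F_2)\oplus\C\big)*L(\F_k)\cong L(\F_{k+2\alpha}),\qquad(2\le k\le\infty),
\]
when the summands have weights $\alpha$ and $1-\alpha$. The algebra
$L(\F_2)\oplus\C$ cannot occur alone, because $\CM$ is a factor. This proves (i).

Conversely, the same computation gives $L(\F_r)\cong\Gamma(L^\infty[0,r/2))$ for
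$r\in[2,\infty]$. The choice $z(E)=1_E$ yields an atomless factorization over the
Borel sets. Finally $L(\F_r)$ embeds in $L(\F_\infty)$, and hence in $L(\F_2)$, so
it is solid.
\end{proof}

\begin{remark}
Divisibility into finitely many equal parts would not suffice in (ii). Let $G$ be
an infinite hyperbolic group with property~(T), and let $H$ be the free product
of infinitely many copies of $G$. Then $L(H)$ is the free product of $n$ copies
of itself for every $n$. It is solid, since $H\subseteq G*\Z$. But it lacks the
Haagerup property, so it is not a free group factor. By Theorem~\ref{thm:FGF} it
has no atomless free factorization over any $\sigma$-algebra.
\end{remark}

\section{Proof of Theorem~\ref{thm:black}}\label{sec:black}

The algebra $\CM=\Gamma(L^2(\R^d;\R^2))$ is generated by two free white noises
$s_1(f)$ and $s_2(f)$, $f\in L^2(\R^d;\R)$. For a Borel set $D$, let $\CW_D$ be
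the subalgebra generated by those with $f$ supported in $D$, and let $\EE^W_D$ be
the conditional expectation onto it. On Fock space $\EE^W_D$ is the second
quantization of multiplication by $1_D$. Hence, for fixed $y\in L^2(\CM)$,
\begin{equation}\label{eq:ac}
\|\EE^W_Dy-\EE^W_{D'}y\|_2\longrightarrow0\quad\text{uniformly as }|D\triangle D'|\to0 .
\end{equation}
Let $p_j$ be the projection onto the closed span of the $s_j(f)$. The same
description shows that
\begin{equation}\label{eq:white}
\sum_{I\in\pi}\|\EE^W_Iy-\tau(y)\|_2^2\longrightarrow\|(p_1+p_2)y\|_2^2
\end{equation}
along partitions $\pi$ in $\CJ$ which consist of a fine grid in a large cube
together with the complement of that cube.

We shall move this factorization by automorphisms which are almost local, but
which displace the first chaos completely.

\begin{lemma}\label{lem:shear}
Let $y_1,\dots,y_k\in L^2(\CM)$, and let $\delta,r>0$. There is a trace preserving
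automorphism $\gamma$ of $\CM$ which commutes with $\theta$ and satisfies
\[
\gamma^{\pm1}(\CW_D)\subseteq\CW_{D^r}\ \text{ for all Borel sets }D,\qquad
\|(p_1+p_2)\gamma^{-1}y_i\|_2<\delta\ \text{ for all }i\le k.
\]
\end{lemma}

\begin{proof}
Let $\CB$ be the algebra generated by $s_2$. By freeness, the map
$a\,s_1(f)\,b\mapsto f\cdot(a\otimes b)$ identifies the closed span of the
elements $a\,s_1(f)\,b$ $(a,b\in\CB)$ with
\[
\mathcal L=L^2\big(\R^d;L^2(\CB)\otimes L^2(\CB)\big).
\]
Let $u$ be a function from $\R^d$ to the selfadjoint unitaries of $\CB$, with a
constant value $u_I$ on each cube $I$ of a grid. Now $\CM$ is the free product of
$\CB$ and the algebras generated by $s_1$ over the cubes. Conjugating each of the
latter by its $u_I$ gives another free generating family. So there is a trace
preserving automorphism $\alpha_u$ which fixes $\CB$, satisfies
$\alpha_u^2=\mathrm{id}$, and sends $s_1(f)$ to $f\cdot(u\otimes u)\in\mathcal L$.

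For $\epsilon>0$ put
\[
u_\epsilon(x)=\operatorname{sign}s_2(1_{B(x,\epsilon)}),\qquad(x\in\R^d),
\]
where $B(x,\epsilon)$ is the open ball. This is a selfadjoint unitary of trace
zero, and it is uniformly $\|\cdot\|_2$-continuous in $x$. Approximate
$u_\epsilon$ uniformly by step functions $u$ as above. Then $\alpha_u$ converges
in $\|\cdot\|_2$ on the generators, hence on polynomials in them, and hence on
all of $\CM$. The limit is a trace preserving automorphism $\alpha_\epsilon$ with
$\alpha_\epsilon^2=\mathrm{id}$. It fixes $\CB$ and sends $s_1(f)$ to
$f\cdot(u_\epsilon\otimes u_\epsilon)$. From this formula we see that
$\alpha_\epsilon(\CW_D)\subseteq\CW_{D^\epsilon}$. Since
$\theta_g(u_\epsilon(x))=u_\epsilon(gx)$, we also see that $\alpha_\epsilon$
commutes with $\theta$.

On $L^2(\CM)$ the map $\alpha_\epsilon$ is a selfadjoint unitary which fixes the
range of $p_2$. Thus $p_2\alpha_\epsilon=p_2$. If $\tilde y$ denotes the
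component in $\mathcal L$ of a vector $y$, then
\[
\|p_1\alpha_\epsilon y\|_2^2=\sup_{\|f\|_2\le1}|\ip{y}{\alpha_\epsilon s_1(f)}|^2
=\int_{\R^d}|\ip{\tilde y(x)}{u_\epsilon(x)\otimes u_\epsilon(x)}|^2\,dx ,
\]
where $s_1$ is extended linearly to complex $f$. For each $x$ the unitary
$u_\epsilon(x)$ is centered and lies in $\CW_{B(x,\epsilon)}$. By \eqref{eq:ac} it
tends weakly to $0$ as $\epsilon\downarrow0$. Dominated convergence now gives
$\|p_1\alpha_\epsilon y\|_2\to0$.

Let $\alpha'_\epsilon$ be defined in the same way, with $s_1$ and $s_2$
interchanged. Choose $\epsilon<r/2$ such that
$\|p_1\alpha_\epsilon y_i\|_2<\delta/2$ for all $i$. Then choose $\epsilon'<r/2$
such that $\|p_2\alpha'_{\epsilon'}\alpha_\epsilon y_i\|_2<\delta/2$ for all $i$.
Since $p_1\alpha'_{\epsilon'}=p_1$, the automorphism
$\gamma=\alpha_\epsilon\alpha'_{\epsilon'}$ has the required properties.
\end{proof}

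The next lemma deals with unbounded random measures.

\begin{lemma}\label{lem:subord}
Let $T_1,\dots,T_n$ be freely independent selfadjoint operators affiliated with a
tracial $W^*$-probability space. Put $G=(i-\sum_jT_j)^{-1}$ and $g=\tau(G)$, and
let $G_j$ be the conditional expectation of $G$ onto $W^*(T_j)$. Then
\[
\sum_{j=1}^n\|G_j-g\|_2^2\ge\frac{\|G-g\|_2^2}{\im(1/g)} .
\]
\end{lemma}

\begin{proof}
Put $F=1/g$. By Biane's subordination theorem \cite{Bi98} we have
$G_j=(\zeta_j-T_j)^{-1}$ for certain numbers $\zeta_j$ in the upper half plane.
The additivity of the Voiculescu transform \cite{BV93}, continued analytically,
gives $\sum_j(F-\zeta_j)=F-i$. The resolvent identity yields
$\|G_j\|_2^2=-\im g/\im\zeta_j=|g|^2\im F/\im\zeta_j$. In particular
$\im\zeta_j\le\im F$, and
\[
\|G_j-g\|_2^2=|g|^2\,\frac{\im(F-\zeta_j)}{\im\zeta_j}\ge
|g|^2\,\frac{\im(F-\zeta_j)}{\im F}.
\]
In the same way $\|G-g\|_2^2=|g|^2\im(F-i)$. Summing over $j$ completes the proof.
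\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:black}]
Fix a dense sequence $(y_i)$ in $L^2(\CM)$, and put $\beta_0=\mathrm{id}$ and
$r_0=1$. Suppose that $\beta_{k-1}$ and $r_{k-1}$ have been chosen. Apply
Lemma~\ref{lem:shear} with $r=r_{k-1}/2$ and $\delta=1/k$ to the vectors
$\beta_{k-1}^{-1}y_i$, $i\le k$. Call the resulting automorphism $\gamma_k$, and
put $\beta_k=\beta_{k-1}\gamma_k$. Then $\|(p_1+p_2)\beta_k^{-1}y_i\|_2<1/k$ for
$i\le k$. By \eqref{eq:white} and \eqref{eq:ac} we can choose first a partition
$\pi_k$ in $\CJ$, and then a positive $r_k<r_{k-1}/2$, such that for all $i\le k$
\begin{align}
&\sum_{I\in\pi_k}\|\EE^W_{I^{r_k}}\beta_k^{-1}y_i-\tau(y_i)\|_2^2<k^{-2},
\label{eq:a}\\
&\|\beta_k^{-1}y_i-\EE^W_{\R^d\setminus D}\,\beta_k^{-1}y_i\|_2<k^{-1}
\quad\text{whenever }|D|\le r_k^{1/k}.\label{eq:b}
\end{align}
Write $E^{-r}=\{x\mid B(x,r)\subseteq E\}$. The locality of $\gamma_k^{\pm1}$ gives
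\begin{equation}\label{eq:nest}
\beta_{k-1}(\CW_{E^{-r_{k-1}}})\subseteq\beta_k(\CW_{E^{-r_{k-1}/2}})
\subseteq\beta_k(\CW_{E^{-r_k}})\subseteq\beta_k(\CW_{E^{r_k}})
\subseteq\beta_{k-1}(\CW_{E^{r_{k-1}}}).
\end{equation}
We define
\[
\CM_E=\bigvee_{k\ge0}\beta_k(\CW_{E^{-r_k}}),\qquad(E\in\CJ).
\]
The algebras on the right increase with $k$. By \eqref{eq:nest} we also have
$\CM_E\subseteq\beta_k(\CW_{E^{r_k}})$ for every $k$.

\emph{This is a free factorization.} Clearly $\CM_\emptyset=\C1$,
$\CM_{\R^d}=\CM$, and $\CM_E$ increases with $E$. Let $E,F\in\CJ$ be disjoint. The
$k$-th algebras in the definitions of $\CM_E$ and $\CM_F$ are free for each $k$,
and hence so are $\CM_E$ and $\CM_F$.

Put $D_k=(\partial E)^{r_k}\cup(\partial F)^{r_k}$. By the definition of $\CJ$ we
have $|D_k|\le r_k^{1/k}$ for all large $k$. From \eqref{eq:b} and the density of
the $y_i$ it follows that
\[
\beta_k\,\EE^W_{\R^d\setminus D_k}\,\beta_k^{-1}y\longrightarrow y,
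\qquad(y\in L^2(\CM)).
\]
Now take $y\in\beta_j(\CW_{(E\cup F)^{-r_j}})$ and $k\ge j$. Then
$\beta_k^{-1}y\in\CW_{E\cup F}$. Since
$(E\cup F)\setminus D_k\subseteq E^{-r_k}\cup F^{-r_k}$, the element
$\beta_k\EE^W_{\R^d\setminus D_k}\beta_k^{-1}y$ belongs to $\CM_E\vee\CM_F$. So
does its limit $y$. Thus $\CM_{E\cup F}=\CM_E\vee\CM_F$.

(i) This holds because every $\beta_k$ commutes with $\theta$.

(ii) Let $E_n\uparrow E$ be open sets in $\CJ$. If $x\in E^{-r_{k-1}/2}$, then the
closed ball of radius $r_k$ around $x$ is a compact subset of $E$. Hence
$E^{-r_{k-1}/2}\subseteq\bigcup_nE_n^{-r_k}$. The first inclusion in
\eqref{eq:nest} now shows that $\CM_E\subseteq\bigvee_n\CM_{E_n}$.

(iii) Let $P$ be the projection onto the first chaos of the new factorization.
For $k\ge i$, the inclusions $\CM_I\subseteq\beta_k(\CW_{I^{r_k}})$ and
\eqref{eq:a} give
\[
\|Py_i\|_2^2\le\sum_{I\in\pi_k}\|\EE_Iy_i-\tau(y_i)\|_2^2<k^{-2}.
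\]
So $P=0$, and the factorization is black.

Finally let $T$ be as in the statement, and put $G=(i-T(E))^{-1}$ and
$g=\tau(G)$. For any partition $\pi$, apply Lemma~\ref{lem:subord} to the
operators $T(E\cap I)$, $I\in\pi$. Since $T(E\cap I)$ is affiliated with $\CM_I$,
we obtain
\[
\|P^\pi G\|_2^2\ge\frac{\|G-g\|_2^2}{\im(1/g)} .
\]
The left hand side tends to $\|PG\|_2^2=0$, while the right hand side does not
depend on $\pi$. Hence $G=g$, and $T(E)$ is a scalar.
\end{proof}

\end{document}
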